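\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mat}{\mathrm{M}}

\title[Polynomial maps between spheres and Hopf invariants]{On polynomial maps between spheres and their Hopf invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
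We determine the Hopf invariants of the real polynomial maps $S^{2p-1}\to S^p$. By a theorem of Wood, these maps are constant unless $p$ is a power of two. When $p$ is a power of two, we prove that the Hopf invariant of any continuous map is also that of a polynomial map. The cases $p=16,32,\ldots$ follow from a more general result, which gives polynomial representatives of the Hopf construction.
\end{abstract}

\maketitle

\section{Introduction}

This article has two aims. The first is to show that, in a wide range of dimensions, the Hopf construction of a bihomogeneous polynomial map is homotopic to a polynomial map. The second is to determine the Hopf invariants of the polynomial maps $S^{2p-1}\to S^p$. Here $S^n$ is the unit sphere of $\RR^{n+1}$, and a map is \emph{polynomial} if its components are restrictions of real polynomials. We reach both aims by starting from a rational map and removing its complex poles without changing its homotopy class.

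These aims belong to the problem of deciding which elements of $\pi_n(S^p)$ contain a polynomial map. It goes back to Baum \cite{Baum}, who represented the image of the stable $J$-homomorphism by quadratic maps in suitable dimensions, and to Wood \cite{Wood}; see \cite[Chapter 13]{BCR} for an account. Wood proved that every polynomial map $S^n\to S^p$ is constant if the interval $(p,n]$ contains a power of two. Th quadratic case was studied by Yiu \cite{Yiu}, and applications to spectral geometry and dynamics appear in \cite{CL}. Much more is known for \emph{regular} maps, where denominators without zeros on the sphere are allowed \cite{BK}.

The Hopf construction turns a map $\mu:S^{r-1}\times S^{m-1}\to S^{p-1}$ into a map $S^{r+m-1}\to S^p$. It is quadratic when $\mu$ is bilinear. For $\mu$ of higher degree, the natural formula has denominators. Our first main result (\emph{Theor}em \ref{th1} below) says that they can be removed.

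\begin{thmA}
Let $p\geq 8$ be even and let $r,m$ be positive integers such that $\max\{r,m\}\leq q\leq p$ for some power of two $q$. Let $\mu:S^{r-1}\times S^{m-1}\to S^{p-1}$ be a polynomial map which is even or odd in each of its two variables. Then the Hopf construction of $\mu$ is homotopic to a polynomial map $S^{r+m-1}\to S^p$.
\end{thmA}

By Serre's theorem \cite{Serre}, the only infinite homotopy groups of spheres are $\pi_p(S^p)$ and, for $p$ even, $\pi_{2p-1}(S^p)$. The former contain infinitely many polynomial classes, as proved by Wood \cite{Wood} for odd $p$ and by Turiel \cite{Tur} for even $p$. In the latter, the elements of infinite order are those with non-zero \emph{Hopf invariant}, and Wood's theorem excludes them unless $p$ is a power of two. The Hopf fibrations settle the cases $p=2,4,8$, and Hurwitz's theorem on the composition of sums of squares shows that their construction stops there. To our knowledge, no polynomial map with non-zero Hopf invariant was known for $p\geq 16$. It is not enough to find a non-constant map. For instance, there are non-constant compositions of quadratic maps $S^{31}\to S^{24}\to S^{16}$, but their Hopf invariant vanishes because $\pi_{31}(S^{24})$ is finite. Our second main result (\emph{Theorem} \ref{th2} below) gives the complete answer.

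\begin{thmB}
Let $p\geq 2$. The set of Hopf invariants of the polynomial maps $S^{2p-1}\to S^p$ is $\ZZ$ if $p\in\{2,4,8\}$, it is $2\ZZ$ if $p\geq 16$ is a power of two, and it is $\{0\}$ otherwise.
\end{thmB}

As a consequence, \emph{Corollary} \ref{c1} lists the groups $\pi_n(S^p)$ with infinitely many polynomial classes. \emph{Corollary} \ref{c2} shows that the dimensions $2,4,8$ of the Hopf fibrations are replaced by all the powers of two when forms of arbitrary degree are admitted, and \emph{Corollary} \ref{c3} deals with Whitehead squares. We do not determine which torsion classes are polynomial.

Let us indicate where our tools come from. The power of two enters through Pfister's matrices for sums of squares \cite{Pf}. We cancel their denominators by taking commutators of elements in suitable congruence subgroups, a device familiar from the $K$-theory of orthogonal groups \cite{SK}. Then we follow the pattern of the classical proofs of strong approximation \cite[Chapter 7]{PR}: the closure of a group of integral points is shown to be large because the rational points normalize it. The production of root elements from a reflection is in the spirit of \cite{Step}. All that we need of these methods is proved below.

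Section \ref{sec2} collects the background. Theorem A is proved in Section \ref{sec3}, and Section \ref{sec4} contains Theorem B and its consequences.

\section{Spheres and orthogonal groups}\label{sec2}

\subsection{The Hopf construction}\label{hopf}
Write the points of $S^{r+m-1}$ as $(b,a)\in\RR^r\times\RR^m$, and set $\RR^{p+1}=\RR^p\oplus\RR e$, where $e$ is the last basis vector. Let $\theta:[0,1]\to[0,\pi]$ be continuous, with $\theta(0)=\pi$ and $\theta(1)=0$. The \emph{Hopf construction} of a continuous map $\mu:S^{r-1}\times S^{m-1}\to S^{p-1}$ is
\begin{equation}\label{eqH}
(b,a)\longmapsto \cos\theta(|b|^2)\,e+\sin\theta(|b|^2)\,\mu\left(\frac{b}{|b|},\frac{a}{|a|}\right).
\end{equation}
Its homotopy class does not depend on $\theta$. The following known facts will be used only in Section \ref{sec4}.
\begin{itemize}
\item[(H1)] If $r=m=p$ and $\mu$ has degrees $d_1$ and $d_2$ in its two variables, then \eqref{eqH} has Hopf invariant $\pm d_1d_2$. Precomposition with a self-map of $S^{2p-1}$ of degree $k$ multiplies the Hopf invariant by $k$ \cite{Hopf}.
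\item[(H2)] For $p\geq 2$, a map $S^{2p-1}\to S^p$ with odd Hopf invariant exists only if $p\in\{2,4,8\}$ \cite{Ad}.
\item[(W1)] If $(p,n]$ contains a power of two, then every polynomial map $S^n\to S^p$ is constant \cite{Wood}.
\item[(W2)] If $n$ is odd, then every integer is the degree of a polynomial self-map of $S^n$ \cite{Wood}.
\end{itemize}

\subsection{Reflections and Eichler transformations}\label{eich}
Let $B$ be a commutative $\RR$-algebra. We equip $B^N$ with the bilinear form $x\cdot y=\sum x_iy_i$ and write $|x|^2=x\cdot x$; no complex conjugation is involved. The corresponding groups are $\OO_N(B)$ and $\SO_N(B)$, and $[g,g']:=gg'g^{-1}g'^{-1}$. If $|v|^2$ is a unit, the \emph{reflection} in $v$ is $\rho_v(z)=z-2(v\cdot z)v/|v|^2$.

Set $(x\wedge y)(z)=(y\cdot z)x-(x\cdot z)y$. If $\xi$ is isotropic and $w\cdot\xi=0$, the \emph{Eichler transformation} $E(\xi,w):=\exp(\xi\wedge w)\in\SO_N(B)$ is given by
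\[
E(\xi,w)z=z+(w\cdot z)\xi-(\xi\cdot z)w-\tfrac12|w|^2(\xi\cdot z)\xi .
\]
It depends only on $\xi\wedge w$, and $E(\xi,w)E(\xi,w')=E(\xi,w+w')$. For $g\in\OO_N(B)$ we have $g\rho_vg^{-1}=\rho_{gv}$ and $gE(\xi,w)g^{-1}=E(g\xi,gw)$.

We will need two more identities. If $|v|^2$ is a unit and $\xi$ is isotropic and orthogonal to $v$, then expanding both sides shows that
\begin{equation}\label{eqR}
\rho_{v+\xi}\,\rho_{v-\xi}=E\left(\xi,4v/|v|^2\right).
\end{equation}
If $\xi$ and $\xi'$ are isotropic and orthogonal to each other, to $w$ and to $w'$, then
\begin{equation}\label{eqC}
[E(\xi,w),E(\xi',w')]=E\left(\xi,-(w\cdot w')\xi'\right).
\end{equation}
Indeed, the Lie bracket of $\xi\wedge w$ and $\xi'\wedge w'$ is $-(w\cdot w')\,\xi\wedge\xi'$, which commutes with both of them.

\subsection{Pfister's matrices}\label{pfi}
Let $q$ be a power of two and let $b=(b_1,\ldots,b_q)$ be indeterminates. For $I\subseteq\{1,\ldots,q\}$, let $b_I$ be the vector obtained from $b$ by replacing the coordinates outside $I$ by zero. Then there are a product $d$ of polynomials $|b_I|^2$, with $I$ proper and non-empty (repetitions allowed), and a $q\times q$ matrix $T$ such that
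\begin{equation}\label{eqP}
dT\in\Mat_q(\RR[b])\quad\text{and}\quad TT^{\top}=T^{\top}T=|b|^2\cdot 1 .
\end{equation}
This follows from Pfister's doubling \cite{Pf}. Take $T=(b_1)$ for $q=1$. If $T_1,T_2$ are the matrices for the two halves of the variables and $t_2$ is the sum of the squares of the second half, take
\[
T=\begin{pmatrix}T_1&T_2\\ T_2&-T_2T_1^{\top}T_2/t_2\end{pmatrix}.
\]

\section{Polynomial representatives of the Hopf construction}\label{sec3}

In this section $p\geq 8$ is even and $N:=p+1$. We denote by $J\in\SO_N(\RR)$ the map that fixes $e$ and is the standard complex structure on $\RR^p$; it preserves each subspace $\RR^{2l}\subseteq\RR^p$. For $b=(b_1,\ldots,b_r)$ and $a=(a_1,\ldots,a_m)$, set
\[
A:=\RR[b,a]/(|b|^2+|a|^2-1),\qquad t:=|b|^2\in A .
\]
Thus $A$ is the domain of polynomial functions on $S^{r+m-1}$. Let $\Sigma$ be the multiplicative set of non-zero polynomials in $\RR[t]$ whose real roots lie in $\{0,1\}$.

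Fix a monic irreducible quadratic polynomial $h\in\RR[t]$. Let $\hat A$ be the $h$-adic completion of $A$ and $L:=\hat A[1/h]$. Then $L$ is a topological ring in which $\hat A$ is open. It contains $\Sigma^{-1}A$, and also the $h$-adic completion $K$ of the field $\RR(t)$. By Hensel's lemma $-1$ is a square in $K$, and we fix an inclusion $\CC\subset K$.

\begin{definition}\label{def}
For $D\in\Sigma$, let $G_h(D)$ be the group of those $g\in\SO_N(A[1/h])$ which can be joined to $1$ by a path $(g_s)_{0\leq s\leq 1}$ such that
\begin{enumerate}
\item $g_s\in\SO_N(A[1/h])$ and $g_s\equiv 1$ modulo $DA[1/h]$, for all $s$;
\item $s\mapsto g_s$ is a continuous map into a finite-dimensional real vector space of matrices.
\end{enumerate}
We set $\Lambda=\Lambda_h:=\bigcap_{D\in\Sigma}\overline{G_h(D)}$, where the closures are taken in $\SO_N(L)$.
\end{definition}

Since $h$ has no real root, such a path defines a homotopy of maps $S^{r+m-1}\to\SO_N(\RR)$. The group $\Lambda$ is closed, and so is its normalizer in $\OO_N(L)$. The next lemma shows that this normalizer is large.

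\begin{lemma}\label{norm}
The following groups normalize $\Lambda$.
\begin{itemize}
\item[(a)] The group $\OO_N(\Sigma^{-1}A)$.
\item[(b)] The orthogonal group of $V=Ke\oplus Kv_1\oplus\cdots\oplus Kv_n$, where $e,v_1,\ldots,v_n\in A^N$ are pairwise orthogonal and $|v_i|^2\in\Sigma$. Here $\OO(V)$ acts on $L^N$ by extension of scalars and as the identity on the orthogonal complement of $V$.
\end{itemize}
In particular, $\OO_N(K)$ normalizes $\Lambda$.
\end{lemma}

\begin{proof}
Let $x\in\OO_N(\Sigma^{-1}A)$ and choose $D_0\in\Sigma$ with $D_0x\in\Mat_N(A)$. Since $x^{-1}=x^{\top}$, we have $xG_h(DD_0^2)x^{-1}\subseteq G_h(D)$ for all $D\in\Sigma$. This proves (a).

The group $\OO(V)$ is generated by reflections $\rho_y$, with $y=y_0e+\sum y_iv_i$ anisotropic. After scaling $y$, we can approximate the $y_i$ by polynomials $y_i'\in\RR[t]$. For every large integer $M$ there is $\lambda\in\RR$ such that the polynomial $(y_0'+\lambda h^M)^2+\sum |v_i|^2y_i'^2$ is positive on $\RR$. Hence $y$ is a limit of vectors $y''\in A^N$ with $|y''|^2\in\Sigma$, and $\rho_y$ is a limit of elements of $\OO_N(\Sigma^{-1}A)$. So (b) follows from (a).
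\end{proof}

We can now prove Theorem A. The key point, that $\Lambda$ contains the constant rotations, is postponed to Lemma \ref{const}.

\begin{theorem}\label{th1}
Assume that $\max\{r,m\}\leq q\leq p$ for some power of two $q$. Let $\mu:S^{r-1}\times S^{m-1}\to S^{p-1}$ be a polynomial map which is even or odd in each variable. Then the Hopf construction of $\mu$ is homotopic to a polynomial map.
\end{theorem}

\begin{proof}
\emph{Step 1: a rational representative.} After symmetrizing and multiplying its monomials by powers of $|b|^2$ and $|a|^2$, we may assume that $\mu$ is bihomogeneous of bidegree $(i,j)$. Then $|\mu|^2=t^i(1-t)^j$ in $A$. We are free to increase $i$ and $j$ by even integers. So we may also assume that $i,j\geq1$ and that either $i=j$ or the larger of them is even. In both cases $\psi:=t^i+(1-t)^j$ is positive on $\RR$. The unit vector
\[
F:=\frac{\left(t^i-(1-t)^j\right)e+2\mu}{\psi}\in A[1/\psi]^N
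\]
defines a map of the form \eqref{eqH}.

\emph{Step 2: for each $h$ there is $\Gamma\in\Lambda_h$ such that $F=\Gamma e$.} The space $V:=Ke\oplus K\mu\oplus KJ\mu$ is as in Lemma \ref{norm}(b), and it contains $F$. Since $\CC\subset K$, the plane $K\mu\oplus KJ\mu$ is hyperbolic. Therefore $\SO(V)\cong\mathrm{PGL}_2(K)$, and the stabilizer of $e$ corresponds to the diagonal torus.

The subgroup $\Lambda\cap\SO(V)$ is normal in $\SO(V)$. By Lemma \ref{const} we have $J\in\Lambda$, and $\rho_\mu$ normalizes $\Lambda$. Thus $\Lambda\cap\SO(V)$ contains $[\rho_\mu,J]=\rho_\mu\rho_{J\mu}\neq1$. Every non-trivial normal subgroup of $\mathrm{PGL}_2(K)$ contains $\mathrm{PSL}_2(K)$, and $\mathrm{PGL}_2(K)$ is the product of $\mathrm{PSL}_2(K)$ and the diagonal torus. As $\SO(V)$ is transitive on the unit vectors of $V$ by Witt's theorem, so is $\Lambda\cap\SO(V)$.

\emph{Step 3: removal of the poles.} Let $h_1,\ldots,h_n$ be the distinct monic irreducible factors of $\psi$. We construct inductively $g_\nu\in G_{h_\nu}(1)$ such that
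\[
F_\nu:=g_\nu^{-1}\cdots g_1^{-1}F\in A[1/(h_{\nu+1}\cdots h_n)]^N .
\]
Suppose that $g_1,\ldots,g_{\nu-1}$ have been chosen. Take $h=h_\nu$ and let $\Gamma$ be as in Step 2. The matrix $x:=g_{\nu-1}^{-1}\cdots g_1^{-1}$ belongs to both $\OO_N(\Sigma^{-1}A)$ and $\OO_N(\hat A)$. By Lemma \ref{norm}(a), $\Gamma':=x\Gamma x^{-1}$ lies in $\Lambda\subseteq\overline{G_h(1)}$. Since $\SO_N(\hat A)$ is open in $\SO_N(L)$, there is $g_\nu\in G_h(1)$ with $g_\nu^{-1}\Gamma'\in\SO_N(\hat A)$. Hence
\[
g_\nu^{-1}F_{\nu-1}=(g_\nu^{-1}\Gamma')\,xe\in\hat A^N .
\]
This vector also has entries in $A[1/(h_\nu\cdots h_n)]$. Because $h^M\hat A\cap A=h^MA$ for all $M$, its entries lie in $A[1/(h_{\nu+1}\cdots h_n)]$, as required.

Finally, $F_n\in A^N$ is a unit vector, that is, a polynomial map to $S^p$. It is homotopic to $F$, because each $g_\nu:S^{r+m-1}\to\SO_N(\RR)$ is homotopic to the constant map $1$.
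\end{proof}

The rest of the section leads to Lemma \ref{const}. Let $q$ be a power of two with $8\leq q\leq p$, and let $T$ and $d$ be as in \eqref{eqP}. Our first task is to find a non-trivial element of $\Lambda$. It will come from the commutator of two matrices, each of them congruent to $1$ along the poles of the other. The next two lemmas supply these matrices.

\begin{lemma}\label{gam}
Let $b=(b_1,\ldots,b_q)$, $t=|b|^2$ and $B=\RR[b][1/t]$. There is $\gamma\in\SO_q(B)$ such that $\gamma\equiv1$ modulo $d^8$ and, at some $b^0\in\RR^q$ with $0<|b^0|<1$ and $d(b^0)\neq0$, the matrix $\gamma(b^0)$ does not preserve all the planes $\langle y,Jy\rangle$, $y\in\RR^q$.
\end{lemma}

\begin{proof}
For $f\in B$, let $C(f)$ be the normal subgroup of $\SO_q(B)$ formed by the matrices congruent to $1$ modulo $f$. Its values at a real point $b\neq0$ form a normal subgroup of $\SO_q(\RR)$. Call $f$ \emph{good} if this subgroup is all of $\SO_q(\RR)$ for $b$ in a dense open set. It is enough to prove that $d^8$ is good.

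We have $[C(f),C(f')]\subseteq C(ff')$, and $\SO_q(\RR)$ is perfect. So products of good elements are good, and it remains to treat $f=|b_I|^2$, with $I$ proper and non-empty. The proper normal subgroups of $\SO_q(\RR)$ are central. Hence it suffices to find an element of $C(f)$ with a non-central value.

The sets $I$ arising in Subsection \ref{pfi} have at most $q/2$ elements. Set $w=b_I$ and $v=b-w$, and let $v'$ be obtained from $v$ by interchanging two coordinates outside $I$. The four vectors $v\pm w$, $v'\pm w$ have square norm $t$, so
\[
R:=\rho_{v+w}\rho_{v-w}\quad\text{and}\quad R':=\rho_{v'+w}\rho_{v'-w}
\]
belong to $\SO_q(B)$. By \eqref{eqR}, they reduce modulo $|w|^2$ to $E(w,4v/t)$ and $E(w,4v'/t)$, which commute. Thus $[R,R']\in C(|b_I|^2)$. Choose a real point where $v\neq0$, $v\cdot v'=0$ and $|w|=|v|\tan(\pi/8)$. There $R$ and $R'$ are quarter turns about perpendicular axes of the space $\langle v,v',w\rangle$, and they fix its orthogonal complement. Their commutator is therefore not central.
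\end{proof}

\begin{lemma}\label{pell}
Let $\chi\in\RR[t]$ be prime to $h$ and without real roots, let $n,M\geq1$, and set $D=(t(1-t)\chi)^n$. Then there are $\alpha,\beta_1,\beta_2\in\RR[t]$ such that $h^M$ divides $\alpha$ and
\[
\alpha^2+t(1-t)D^2(\beta_1^2+\beta_2^2)=1 .
\]
\end{lemma}

\begin{proof}
The polynomials $U=t(t\chi)^{2n}$, $W=(1-t)^{2n+1}$ and $h^M$ are pairwise coprime. Choose $X_0,Y_0\in\RR[t]$ with $UX_0+WY_0=1$ and $UX_0\equiv 1/2$ modulo $h^M$. For any $\varphi\in\RR[t]$, both properties also hold for
\[
X=X_0+h^MW\varphi,\qquad Y=Y_0-h^MU\varphi .
\]
We claim that $\varphi$ can be chosen so that $X$ and $Y$ are positive on $\RR$.

At each real $t$, at least one of $U(t)$ and $W(t)$ is positive. Hence the values of $\varphi(t)$ giving $X(t)>0$ and $Y(t)>0$ form a non-empty open interval. This interval is unbounded above if $t\leq0$ and unbounded below if $t\geq1$. For $|t|\geq2$, its finite endpoint is bounded in absolute value by a polynomial. By a partition of unity and the Weierstrass theorem, some polynomial $\varphi_0$ takes its values in these intervals on $[-2,2]$. Then $\varphi=\varphi_0-(2t/3)^{2k+1}$ works for large $k$. Indeed, the correction is small on $[-1,1]$, it has the favourable sign for $|t|\geq1$, and it dominates any fixed polynomial for $|t|\geq2$.

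Now set $\alpha=UX-WY=2UX-1$. Then $h^M$ divides $\alpha$ and
\[
1-\alpha^2=4UWXY=t(1-t)D^2\cdot4XY.
\]
The positive polynomial $4XY$ is a sum of two squares in $\RR[t]$.
\end{proof}

\begin{lemma}\label{seed}
Assume that $r=m=q$ and set $A_1=A[1/(t(1-t))]$. Then $\Lambda\cap\SO_N(A_1)\neq\{1\}$.
\end{lemma}

\begin{proof}
We first observe that $d$ is not a zero divisor on $A/fA$, for any non-constant $f\in\RR[t]$. We may assume that $f$ is irreducible. If $\tau$ is the class of $t$ in the field $k=\RR[t]/(f)$, then
\[
A/fA=k[b]/(|b|^2-\tau)\otimes_k k[a]/(|a|^2-1+\tau).
\]
This ring is free over the first factor, which is a domain where $d\neq0$. The observation follows, and it implies that
\begin{equation}\label{eqI}
A[1/d]\cap\Sigma^{-1}A=A .
\end{equation}

Let $\gamma$ be as in Lemma \ref{gam}, extended by the identity to an $N\times N$ matrix, and fix $l$ such that $t^l\gamma$ has entries in $A$. Take $D$, $M$, $\alpha$, $\beta_1$, $\beta_2$ as in Lemma \ref{pell}, with $n\geq2l$, and set
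\[
y=D(\beta_1+\beta_2J)Ta,\qquad u=\alpha e+y,\qquad u'=\alpha e+Jy .
\]
Since $|Ta|^2=t(1-t)$, both $u$ and $u'$ are unit vectors. Define
\[
\delta:=\rho_u\rho_{u'}\quad\text{and}\quad g:=[\delta,\gamma].
\]
The matrices $d^4\delta^{\pm1}$ have entries in $A$. Since $\gamma\equiv 1$ modulo $d^8$, the matrix $\delta\gamma\delta^{-1}=1+\delta(\gamma-1)\delta^{-1}$ has entries in $A[1/t]$, and so does $g$. On the other hand $u\equiv u'$, and hence $\delta\equiv1$, modulo $DA[1/d]$. Thus
\[
g-1=\left((\delta-1)\gamma-\gamma(\delta-1)\right)\delta^{-1}\gamma^{-1}\in Dt^{-2l}\,\Mat_N(A[1/d]).
\]
Applying \eqref{eqI} to the entries of $t^{2l}(g-1)/D$, we get
\begin{equation}\label{eqG}
g\in\SO_N(A)\quad\text{and}\quad g\equiv1\ \text{ modulo } (D/t^{2l})A .
\end{equation}

Next we compute $g$ modulo $h^M$. Set $\kappa:=\rho_{Ta}\rho_{JTa}=1-2P$, where $P$ is the orthogonal projection on the span of $Ta$ and $JTa$. Then
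\[
yy^{\top}+(Jy)(Jy)^{\top}=|y|^2P=(1-\alpha^2)P.
\]
As $y\cdot Jy=0$ and $h^M$ divides $\alpha$, we have $\delta\equiv\kappa$ modulo $h^MA_1[1/d]$. Therefore $g$ is congruent to $g_\infty:=[\kappa,\gamma]$ modulo the same ideal. The matrix $g_\infty$ has entries in $A_1$, because $d^2\kappa$ does and $\gamma\equiv 1$ modulo $d^8$. Since $d$ is not a zero divisor modulo $h^M$, we conclude that
\begin{equation}\label{eqL}
g\equiv g_\infty\ \text{ modulo } h^MA_1\subseteq h^M\hat A .
\end{equation}

Notice that $g_\infty$ depends neither on $D$ nor on $M$. At the points $(b^0,a)$ of the sphere, the vector $T(b^0)a$ takes every direction of $\RR^q$. By Lemma \ref{gam}, $g_\infty\neq1$ at one of these points. As $N$ is odd, $\SO_N(\RR)$ has trivial center, and there is $\sigma\in\SO_N(\RR)$ with $[g_\infty,\sigma]\neq1$.

Let $D_1\in\Sigma$. Choose $D$ so that $D_1$ divides $D/t^{2l}$ in $\RR[t][1/h]$, and join $1$ to $\sigma$ by a path $\sigma_s$ in $\SO_N(\RR)$. By \eqref{eqG}, the path $[g,\sigma_s]$ shows that $[g,\sigma]\in G_h(D_1)$. Letting $M\to\infty$ in \eqref{eqL}, we obtain $[g_\infty,\sigma]\in\overline{G_h(D_1)}$. Since $D_1$ is arbitrary, $[g_\infty,\sigma]\in\Lambda$.
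\end{proof}

\begin{lemma}\label{const}
If $\max\{r,m\}\leq q\leq p$ for some power of two $q$, then $\SO_N(\CC)\subseteq\Lambda$.
\end{lemma}

\begin{proof}
Since $p\geq 8$, we may assume that $q\geq8$. Setting some coordinates equal to zero gives a continuous map between the rings $L$ which respects the groups $G_h(D)$. Hence we may also assume that $r=m=q$. We will use freely that $\OO_N(K)$ normalizes $\Lambda$.

Call $(\xi,\eta)$ \emph{admissible} if it is a basis of a totally isotropic plane of $\CC^N$. By Witt's theorem, the set
\[
\mathcal P:=\{f\in L\mid E(\xi,f\eta)\in\Lambda\}
\]
does not depend on the admissible pair. It is an additive group. Choose isotropic vectors $\omega,\omega'\in\CC^N$, orthogonal to $\xi$ and $\eta$, with $\omega\cdot\omega'=-1$. By \eqref{eqC},
\[
[E(\xi,f\omega),E(\eta,f'\omega')]=E(\xi,ff'\eta).
\]
It follows that $\mathcal P$ is a $K$-vector space closed under products. The compact group $\SO_q(\RR)\times\SO_q(\RR)$ acts on $L$ through the variables $(b,a)$. This action fixes $K$ and preserves every $G_h(D)$, so it preserves $\mathcal P$.

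Let $g\neq1$ be an element of $\Lambda\cap\SO_N(A_1)$, given by Lemma \ref{seed}. It is not a scalar matrix, because $N$ is odd. So there are orthonormal vectors $v,v_1,v_2\in\RR^N$ such that $u:=gv$ satisfies $u\cdot v_1\neq0$. We claim that
\begin{equation}\label{eqS}
(\xi\cdot u)^2\in\mathcal P\quad\text{for every non-zero isotropic $\xi\in\CC^N$ orthogonal to $v$.}
\end{equation}
Complete $\xi$ to an admissible pair $(\xi,\eta)$ orthogonal to $v$, and set
\[
s=\xi\cdot u,\qquad \zeta=(\eta\cdot u)\xi-s\eta,\qquad x=E(\xi,\eta/4).
\]
The vector $\zeta$ is isotropic and orthogonal to $u$. Moreover $xv=v$ and $x^{\pm1}u=u\pm\zeta/4$. Consider the quotient by $\Lambda$ of its normalizer. There $\rho_u=g\rho_vg^{-1}$ has the same class as $\rho_v$. Hence so do the reflections $\rho_{u\pm\zeta/4}=x^{\pm1}\rho_ux^{\mp1}$. By \eqref{eqR}, their product $E(\zeta,u)$ lies in $\Lambda$. Consequently $E(\xi,v)$ has the same class as its conjugate
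\[
E(\zeta,u)E(\xi,v)E(\zeta,u)^{-1}=E\left(\xi+s\zeta,\,v+(u\cdot v)\zeta\right),
\]
and the commutator of these two elements lies in $\Lambda$. By \eqref{eqC}, this commutator is $E(\xi,-\xi-s\zeta)=E(\xi,s^2\eta)$. This proves \eqref{eqS}.

Apply \eqref{eqS} to $\xi=v_1\pm\sqrt{-1}\,v_2$ and multiply. We obtain
\[
f:=\left((u\cdot v_1)^2+(u\cdot v_2)^2\right)^2\in\mathcal P\cap A_1 .
\]
The translates of $f$ under $\SO_q(\RR)\times\SO_q(\RR)$ span a finite-dimensional real subspace of $\mathcal P$, so their average belongs to $\mathcal P$. This average is a rational function of $t$. It is not zero, because $f$ is non-negative and does not vanish identically on the part $0<t<1$ of the sphere. Thus $\mathcal P$ contains a non-zero element of $K$, and then $1\in\mathcal P$. So $\Lambda\cap\SO_N(\CC)$ is a non-trivial normal subgroup of $\SO_N(\CC)$. This group is simple because $N$ is odd, and the lemma follows.
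\end{proof}

\section{Hopf invariants of polynomial maps}\label{sec4}

We now apply Theorem \ref{th1} to the map defined by the reflections of $\RR^p$. This gives Theorem B of the introduction.

\begin{theorem}\label{th2}
Let $p\geq2$ and let $\mathcal H_p$ be the set of Hopf invariants of the polynomial maps $S^{2p-1}\to S^p$. Then
\[
\mathcal H_p=\begin{cases}\ZZ&\text{if } p\in\{2,4,8\},\\ 2\ZZ&\text{if $p\geq16$ is a power of two},\\ \{0\}&\text{otherwise.}\end{cases}
\]
\end{theorem}

\begin{proof}
If $p$ is not a power of two, then $(p,2p-1]$ contains one, and (W1) gives $\mathcal H_p=\{0\}$. In general, (W2) and (H1) show that $\mathcal H_p$ is stable under multiplication by integers. For $p=2,4,8$ the Hopf fibrations are quadratic and have Hopf invariant $\pm1$, so $\mathcal H_p=\ZZ$.

Let $p\geq16$ be a power of two. Then $\mathcal H_p\subseteq2\ZZ$ by (H2). Consider
\[
\mu:S^{p-1}\times S^{p-1}\to S^{p-1},\qquad \mu(b,a)=\rho_b(a)=a-2(a\cdot b)b .
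\]
This map is even in $b$ and odd in $a$. It has degree $-1$ in $a$. As a function of $b$, it is generically two-to-one with antipodal fibres, and the antipodal map of $S^{p-1}$ preserves the orientation. So it has degree $\pm2$ in $b$. By (H1), its Hopf construction has Hopf invariant $\pm2$. By Theorem \ref{th1}, with $r=m=q=p$, this Hopf construction is homotopic to a polynomial map. Hence $\mathcal H_p=2\ZZ$.
\end{proof}

Our first consequence is that Wood's obstruction is the only one for classes of infinite order, up to taking multiples.

\begin{corollary}\label{c1}
Let $n,p\geq1$. The polynomial maps $S^n\to S^p$ represent infinitely many homotopy classes if and only if either $n=p$, or $p\geq2$ is a power of two and $n=2p-1$.
\end{corollary}

\begin{proof}
The group $\pi_n(S^p)$ is finite unless $n=p$, or $p$ is even and $n=2p-1$ \cite{Serre}. Every odd integer is the degree of a polynomial self-map of $S^p$, by (W2) if $p$ is odd and by \cite{Tur} if $p$ is even. The case $n=2p-1$ follows from Theorem \ref{th2} and (W1).
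\end{proof}

The result can also be expressed in terms of identities between sums of squares.

\begin{corollary}\label{c2}
An integer $p\geq2$ is a power of two if and only if there are real forms $f_0,\ldots,f_p$, of the same degree $k$, such that
\[
f_0^2+\cdots+f_p^2=(x_1^2+\cdots+x_{2p}^2)^k
\]
and the map $(f_0,\ldots,f_p):S^{2p-1}\to S^p$ has non-zero Hopf invariant.
\end{corollary}

\begin{proof}
If such forms exist, then $p$ is a power of two by Theorem \ref{th2}. Conversely, take a polynomial map with Hopf invariant $2$. Precompose it with the self-map $x\mapsto\rho_x(x^0)$ of $S^{2p-1}$, where $x^0$ is a fixed unit vector. The composite has Hopf invariant $\pm4$, and all its monomials have even degree. Multiplying them by powers of $|x|^2$, we obtain the required forms.
\end{proof}

Finally, Theorem \ref{th1} controls the homotopy class itself, and not only its Hopf invariant. Let $\iota_p$ be the class of the identity of $S^p$.

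\begin{corollary}\label{c3}
Let $p\geq8$. The Whitehead square $[\iota_p,\iota_p]\in\pi_{2p-1}(S^p)$ contains a polynomial map if and only if $p$ is a power of two. In that case, so do all its multiples.
\end{corollary}

\begin{proof}
The class $[\iota_p,\iota_p]$ is non-zero for $p\neq1,3,7$ \cite{Ad}, so the condition is necessary by (W1). For a fixed $b^0\in S^{p-1}$, the map $b\mapsto\rho_b\rho_{b^0}$ is a clutching function of the tangent bundle of $S^p$. Its image under the $J$-homomorphism $\pi_{p-1}(\SO_p(\RR))\to\pi_{2p-1}(S^p)$ is $\pm[\iota_p,\iota_p]$ \cite{JW}. Up to sign, this image is the Hopf construction of $(b,a)\mapsto\rho_b\rho_{b^0}(a)$. The result follows from Theorem \ref{th1} and (W2).
\end{proof}

\begin{remark}
The rational map in Step 1 of the proof of Theorem \ref{th1} exists for every even $p$. For $\mu(b,a)=\rho_b(a)$ it is
\[
F=\frac{(t^2+t-1)\,e+2\left(ta-2(a\cdot b)b\right)}{t^2-t+1},\qquad t=|b|^2,
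\]
a regular map with Hopf invariant $\pm2$. For $p\geq 8$, our results show that its denominator can be removed by a homotopy exactly when $p$ is a power of two. We have not tried to bound the degree of the resulting polynomial map.
\end{remark}

\end{document}
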